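\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\HS}{\mathfrak S^2}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\title[Soliton resolution at positive density]{Soliton resolution for the one-dimensional Hartree equation for infinitely many particles with contact interaction}
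\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-dimensional Hartree equation with a repulsive contact interaction of any strength around a homogeneous gas at positive temperature. The perturbation is any state of finite relative entropy, with no smallness or additional decay. We prove that the density resolves into a dispersing part and explicit reflectionless waves. For generic data and in time average, these waves are dark solitons, one for each eigenvalue of a Lax operator. The mean square of the density fluctuation converges to an explicit sum over the eigenvalues, so the density returns to equilibrium in the mean exactly when there are none. The proof uses a nonlinear transformation that removes the background, and an asymptotic velocity obtained from a triangular form of the Lax operator.
\end{abstract}

\maketitle

\section{Introduction}

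\subsection{Long-time dynamics of an infinite quantum gas}

The Hartree equation
$$i\partial_t\gamma=[-\Delta+w*\rho_\gamma,\gamma],\qquad \rho_\gamma(x)=\gamma(x,x),$$
governs the one-body density matrix of a quantum gas in the mean-field approximation. Each Fourier multiplier $\gamma_g=g(-i\nabla)$ is a stationary solution with constant density. Lewin and Sabin \cite{LS1} constructed global solutions for all data of finite entropy relative to a thermal state. Hadama and Hong \cite{HH} extended this to interactions that are finite measures, in dimensions three and one. The conserved free energy keeps these solutions at bounded distance from $\gamma_g$, but it does not tell us what they look like for large $t$.

To our knowledge, the published answers to this question concern small perturbations in dimension $d\ge2$, and they show that the gas returns to equilibrium. See \cite{LS2} for $d=2$, \cite{CHP,CdS,Ha,BHS} for higher dimensions and singular interactions, and \cite{NY} for the exchange term.

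In dimension one, with $w$ a delta function, the gas carries dark solitons \cite{DKMM,CCMCS}. The natural conjecture is then that every solution resolves into solitons and radiation. For the scalar cubic Schr\"odinger equation, results of this type have been obtained by Riemann--Hilbert methods for data in weighted spaces \cite{BJM,CJ}. Without weights, even the usual form of modified scattering fails \cite{Ch}. In our setting there are infinitely many components, and finite entropy provides neither a weight nor a finite trace. In this article, we describe the long-time behavior in this whole class.

\subsection{Statement of the main results}

Let $p=-i\partial_x$ and $w=2\kappa\delta_0$ with $\kappa\neq0$. For $\gamma=g(p)+Q$, the equation reads
\begin{equation}\label{NLH}
i\partial_tQ=[p^2+V,\,g(p)+Q],\qquad V=2\kappa\rho_Q .
\end{equation}
We take $Q$ in the space $\cH$ of self-adjoint operators whose kernel belongs to $H^1(\R^2)$. By Klein's inequality (see \cite[Section 3]{HH}), $\cH$ contains every perturbation of finite relative entropy. Set
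$$\check g(s)=\frac1{2\pi}\int g(\xi)e^{i\xi s}d\xi,\qquad \ell(k)=k+\frac{\kappa}{2\pi}\int\frac{g(\xi)}{k-\xi}\,d\xi\quad(k\in\C_+).$$
Throughout, we assume the following.
\begin{enumerate}
\item[(H1)] $g$ is real, and $\check g$ and its first three derivatives decay exponentially.
\item[(H2)] $\ell$ is injective on $\overline{\C_+}$, and $\ell'\ne0$ on $\R$.
\end{enumerate}
Condition (H2) is a form of the Penrose condition. Both conditions hold for the Fermi, Bose and Boltzmann gases at positive temperature and \emph{every} $\kappa>0$ (Lemma \ref{lem:ell}).

Let $K_+$ denote the operator with kernel $K(x,y)\one_{y>x}$, and define the Lax operator
$$L=p-i\kappa\gamma_+=\ell(p)-i\kappa Q_+ .$$
Our first result removes the background.

\begin{theorem}\label{thm:miura}
For every $Q_0\in\cH$, \eqref{NLH} has a unique solution $Q\in C(\R;\cH)$ with $V\in L^2_{\rm loc}H^1$, and $\sup_t\|Q(t)\|_{\cH}<\infty$. The formula $\ell^{-1}(L)=p-i\Gamma_+$ defines a homeomorphism $Q\mapsto\Gamma$ of $\cH$. It satisfies $\rho_\Gamma=\kappa\rho_Q$, and it maps solutions of \eqref{NLH} to solutions of
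$$i\partial_t\Gamma=[p^2+2\rho_\Gamma,\Gamma].$$
\end{theorem}

For finite entropy data, these are the solutions of \cite[Theorem A.1]{HH}. The operator $\Gamma$ has no sign and need not be trace class.

The eigenvalues of $L$ in $\ell(\C_+)$ are conserved. We write them as $\ell(k_j)$, repeated according to algebraic multiplicity, with
$$k_j=a_j+ib_j,\qquad b_j>0,$$
and we call the $k_j$ the \emph{eigenvalues of the solution}. There may be infinitely many.

\begin{definition}\label{def:sol}
Let $C$ be a Hilbert--Schmidt operator on a Hilbert space $\cE$. A \emph{$C$-soliton} is a function
$$W(x)=2\,Y(x)\,i(C-C^*)\,Y(x)^*,\qquad Y(x)=yS(x)^{-1},\qquad S(x)=e^{-ixC}(1-G)+e^{-ixC^*}G,$$
where the operator $0\le G\le1$ and the linear form $y$ on $\cE$ satisfy the rank-one condition
\begin{equation}\label{rankone}
GC(1-G)-(1-G)C^*G=i\,y^*y .
\end{equation}
\end{definition}

The operator $S(x)$ is invertible. Indeed, $S(x)-1$ is compact, and the two summands of $S(x)u$ have inner product $\langle u,G(1-G)u\rangle\ge0$, so $S(x)$ is injective. If $C$ is a matrix, then $W=-2\partial_x^2\log\det S$, which is the multi-soliton formula of Kasman and Gekhtman \cite{KG}. The scalar $C=ib$ gives $0$ and the translates of
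$$W_b(x)=-2b^2\sech^2(bx).$$

The main theorem applies to all data and all times.

\begin{theorem}[Soliton resolution]\label{thm:main}
Let $Q_0\in\cH$. There are an at most countable set $\Lambda\subset\R$, containing every $a_j$, and Hilbert--Schmidt operators $C_a$, $a\in\Lambda$, with the following properties.
\begin{enumerate}
\item[$(i)$] The nonzero spectrum of $C_a$ consists of the numbers $ib_j$ with $a_j=a$, with the same multiplicities.
\item[$(ii)$] Every sequence $t_n\to\infty$ has a subsequence along which
$$\lim_{I\to\infty}\limsup_{n\to\infty}\Big\|V(t_n)-\sum_{i\le I}W^i(\cdot-x_n^i)\Big\|_{L^2}=0 .$$
Here the sum may be finite or empty, $W^i$ is a $C_{a^i}$-soliton with $a^i\in\Lambda$, $x_n^i/t_n\to2a^i$, and $|x_n^i-x_n^{i'}|\to\infty$ for $i\ne i'$.
\item[$(iii)$] The translates of $Q(t_n)$ by $x_n^i$ converge weakly in $\cH$. Under the map of Theorem \ref{thm:miura}, the limit corresponds to the kernel $e^{ia(x-x')}Y(x)\,i(C-C^*)\,Y(x')^*$ built from the data of $W^i$, with $a=a^i$.
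\end{enumerate}
\end{theorem}

The operator $C_a$ may have a quasinilpotent part, which the eigenvalues do not detect. The next formula shows that only the eigenvalues count in time average.

\begin{theorem}[Mean trace formula]\label{thm:trace}
For every $Q_0\in\cH$,
$$\lim_{T\to\infty}\frac1T\int_0^T\|\rho_{Q(t)}\|_{L^2}^2\,dt=\frac4{3\kappa^2}\sum_jb_j^3 .$$
In particular, the density returns to equilibrium in the mean if and only if the solution has no eigenvalue.
\end{theorem}

We call $Q_0$ \emph{generic} if its eigenvalues are simple and have distinct real parts. We call it \emph{localized} if $e^{\epsilon(|x|+|y|)}Q_0(x,y)\in L^2(\R^2)$ for some $\epsilon>0$.

\begin{theorem}[Resolution into dark solitons]\label{thm:classical}
Let $Q_0\in\cH$.
\begin{enumerate}
\item[$(i)$] Generic data form a dense $G_\delta$ subset of $\cH$. For such data there are $x_j(t)=2a_jt+o(t)$ such that, for every $J$,
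$$\lim_{T\to\infty}\frac1T\int_0^T\Big\|V(t)-\sum_{j\le J}W_{b_j}(\cdot-x_j(t))\Big\|_{L^2}^2dt=\frac{16}3\sum_{j>J}b_j^3 .$$
\item[$(ii)$] If $Q_0$ is localized, then there are finitely many eigenvalues, $\Lambda=\{a_j\}$, and every $C_a$ is an invertible matrix. If $Q_0$ is also generic, then $\|V(t)-\sum_jW_{b_j}(\cdot-x_j(t))\|_{L^2}\to0$ as $t\to\infty$, for some $x_j(t)=2a_jt+o(t)$.
\end{enumerate}
\end{theorem}

\begin{remark}
$(i)$ For $k=a+ib\in\C_+$, put $\psi_\xi=e^{i\xi x}\frac{\xi-a+ib\tanh bx}{\xi-a+ib}$ and $e=\sqrt{b/2}\,e^{iax}\sech bx$. The state
$$\gamma=\frac1{2\pi}\int g(\xi)|\psi_\xi\rangle\langle\psi_\xi|\,d\xi-\frac2\kappa\im\ell(k)\,|e\rangle\langle e|$$
has potential $W_b$ and travels with velocity $2a$. This is the dark soliton. For the Fermi gas and small $b$, it satisfies $0\le\gamma\le1$.\\
$(ii)$ We do not know whether the time average in Theorem \ref{thm:classical}$(i)$ can be dropped. Quasinilpotent parts should correspond to slowly decaying waves such as the rogue waves of infinite order in \cite{BM}.\\
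$(iii)$ The contact interaction is essential to the proof. The Fermi sea at zero temperature violates (H1) and is not covered.
\end{remark}

\subsection{Ideas of proof}

The operator $L$ is the density matrix form of the Lax operator of the vector Schr\"odinger equation \cite{KSS}, and the function $\ell$ goes back to Zakharov \cite{Za}. Since $L$ is triangular, holomorphic functions of $L$ are triangular as well. Choosing the function $\ell^{-1}$ produces a Lax operator $\cP=p-i\Gamma_+$ that is a Hilbert--Schmidt perturbation of $p$.

The key step is to show that the flow sorts wave functions in space according to the real part of the spectrum of $\cP$. This is an analogue of the sorting property of the Toda lattice \cite{Mo,DLT}. We prove it by a Gronwall inequality along straight lines in space-time, which uses only the Hilbert--Schmidt norm of $\Gamma$. The result is an asymptotic velocity $2A$ in the sense of \cite{DG}, where $A$ is the real diagonal of a triangular form of $\cP$ in the spirit of \cite{GK}.

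The continuous subspace of $A$ disperses. On an eigenspace of $A$, the Lax equation becomes asymptotically a Riccati equation in $x$, whose solutions are the $C$-solitons. A virial identity then gives Theorem \ref{thm:trace}, which resembles the trace formula of \cite{ZF}. For Theorem \ref{thm:classical}$(i)$, we combine it with a binary Darboux transformation \cite{MS}.

\subsection{Outline of the paper}
Section \ref{sec:prelim} contains preliminaries. Theorem \ref{thm:miura} is proved in Section \ref{sec:lax}, and the asymptotic velocity is constructed in Section \ref{sec:velocity}. Theorems \ref{thm:main}, \ref{thm:trace} and \ref{thm:classical} are proved in Sections \ref{sec:resolution}, \ref{sec:trace} and \ref{sec:classical}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Operator spaces and local well-posedness}
We identify operators with their kernels. Thus the Hilbert--Schmidt class is $\HS=L^2(\R^2)$, and $\|K\|_{H^1}\sim\|\langle p\rangle K\|_{\HS}+\|K\langle p\rangle\|_{\HS}$. Inner products are antilinear in the first variable. Put $\cU_tK=e^{-itp^2}Ke^{itp^2}$. Then
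\begin{equation}\label{density}
\|\rho_K\|_{H^{1/2}}\ls\|K\|_{H^1},\qquad\|\rho_{\cU_tK}\|_{L^2_t\dot H^{1/2}}=c\|K\|_{\HS},\qquad\|\rho_{\cU_tK}\|_{L^2_t\dot H^1}\ls\|K\|_{H^1}.
\end{equation}
The first bound is the trace theorem. The other two follow from Plancherel's theorem in $t$, since at spatial frequency $k$ the phase is $2k\xi-k^2$.

\begin{lemma}\label{lem:lwp}
For $Q_0\in\cH$, \eqref{NLH} has a unique solution with $Q\in C_t\cH$ and $V\in L_t^2H^1$ on an interval whose length depends only on $\|Q_0\|_\cH$. The propagator $U(t)$ of $p^2+V(t)$ is unitary, it preserves $H^1$, and $\gamma(t)=U(t)\gamma_0U(t)^*$.
\end{lemma}

\begin{proof}
Since $H^1(\R)$ multiplies $H^1(\R;L^2)$, we have $\|[V,g(p)+Q]\|_{H^1}\ls\|V\|_{H^1}(1+\|Q\|_{H^1})$. By \eqref{density}, the Duhamel map is a contraction for the pair $(Q,V)\in C_t\cH\times L^2_tH^1$ on a short interval. The remaining claims are linear theory for $V\in L^1_tH^1$.
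\end{proof}

\subsection{Triangular operators}
A bounded operator is \emph{triangular} if it leaves every $L^2(-\infty,x)$ invariant. Examples are the multipliers whose symbol is bounded and holomorphic in $\C_+$. Compression to an interval is multiplicative on triangular operators.

A triangular Hilbert--Schmidt operator is called \emph{Volterra}; its kernel is supported in $y>x$. If $B$ is Volterra and $\|B(x,\cdot)\|_{L^2}\le q(x)$, then $|Bu(x)|\le q(x)\|\one_{>x}u\|$. By iteration, any Volterra operators with the common majorant $q$ satisfy
\begin{equation}\label{volterra}
\|B_1\cdots B_j\|\le\|q\|_{L^2}^j/\sqrt{j!}\,.
\end{equation}
The same bound holds for strictly upper triangular matrices.

\subsection{The function $\ell$}
\begin{lemma}\label{lem:ell}
$(i)$ Under \textup{(H1)} and \textup{(H2)}, there is $\delta>0$ such that $\ell$ is holomorphic on $\{\im k\ge-5\delta\}$ and satisfies there
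$$|\ell(k)-\ell(z)|\sim|k-z|,\qquad \ell(k)=k+c_1k^{-1}+c_2k^{-2}+O(|k|^{-3}).$$
$(ii)$ If \textup{(H1)} holds, $\kappa>0$, $g$ is even and $g'<0$ on $(0,\infty)$, then \textup{(H2)} holds.
\end{lemma}

\begin{proof}
$(i)$ We have $\ell(k)=k-i\kappa\int_0^\infty\check g(-s)e^{iks}ds$. This gives the continuation, the expansion, and $\ell'\to1$ at infinity. The quotient $\frac{\ell(k)-\ell(z)}{k-z}$ is continuous, tends to $1$ as $|k|+|z|\to\infty$, and does not vanish on $\overline{\C_+}\times\overline{\C_+}$. Hence it is bounded below on a slightly larger set.

$(ii)$ On $\R$, $\im\ell=-\kappa g/2$. The real part is odd, and for $\xi\ge0$,
$$\re\ell(\xi)=\xi+\frac\kappa{2\pi}\int_0^\infty\frac{g(\xi-s)-g(\xi+s)}s\,ds\ge\xi .$$
So $\ell$ is injective on $\R$, with $\im\ell'\neq0$ away from $0$ and $\re\ell'(0)\ge1$. The argument principle gives injectivity on $\overline{\C_+}$.
\end{proof}

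The thermal distributions are even, strictly decreasing in $|\xi|$, and holomorphic with Gaussian decay in a strip. They therefore satisfy (H1) and (H2).

\section{The Lax operator and the removal of the background}\label{sec:lax}

\subsection{The Lax equation}
\begin{proposition}\label{prop:lax}
For the solution in Lemma \ref{lem:lwp}, $L(t)=U(t)L(0)U(t)^*$ on $H^1$.
\end{proposition}

\begin{proof}
For a Schwartz kernel $K$, integration by parts gives $[p^2,K_+]=[p^2,K]_++2\rho_K'$. Hence
$$(\cU_tK)_+=\cU_t(K_+)+2i\int_0^t\cU_{t-s}\big(\rho_{\cU_sK}'\big)\,ds .$$
By \eqref{density}, this extends to $K\in H^1(\R^2)$ as an identity between operators $H^1\to L^2$. We insert it in Duhamel's formula for $Q$. Since $[V,\gamma]_+=[V,\gamma_+]$ and $[V,p]=iV'=2i\kappa\rho_Q'$, we obtain
$$L(t)=\cU_tL(0)-i\int_0^t\cU_{t-s}[V(s),L(s)]\,ds .$$
The operator $U(t)L(0)U(t)^*$ solves the same linear equation. The map $[V,\cdot\,]$ has norm $\ls\|V\|_{H^1}$ on operators $H^1\to L^2$, so Gronwall's inequality gives the claim.
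\end{proof}

\subsection{A triangular functional calculus}
Let $(\varphi,\psi)$ be either $(\ell,\ell^{-1})$ or $(\mathrm{id},\ell)$. For $K\in\cH$, put $T=\varphi(p)-iK_+$. For $\lambda=\varphi(z)$ with $-4\delta\le\im z\le-\delta$, the operator $R_0(\lambda)=(\lambda-\varphi(p))^{-1}$ is triangular and uniformly bounded. By \eqref{volterra}, so is
\begin{equation}\label{neumann}
R(\lambda)=(\lambda-T)^{-1}=\sum_{j\ge0}(-iR_0K_+)^jR_0 .
\end{equation}
Consequently $\|pR\|+\|Rp\|\ls\langle\lambda\rangle$. The constants depend only on $\|K\|_{\HS}$.

Let $\lambda_1=\varphi(-3i\delta)$ and $\lambda_2=\varphi(-4i\delta)$. By Lemma \ref{lem:ell}, we can write
$$\psi(\lambda)=\lambda+\sum_{j=1,2}\frac{\alpha_j}{\lambda_j-\lambda}+h(\lambda),\qquad h(\lambda)=O(|\lambda|^{-3}).$$
We define
\begin{equation}\label{calculus}
\psi(T)=T+\sum_{j=1,2}\alpha_jR(\lambda_j)+\frac1{2\pi i}\int_{\varphi(\R-i\eta)}h(\lambda)R(\lambda)\,d\lambda .
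\end{equation}
This does not depend on $\eta\in[\delta,2\delta]$.

\begin{lemma}\label{lem:calculus}
We have $\psi(T)=(\psi\circ\varphi)(p)-iK'_+$, where $K'\in\cH$ and $\rho_{K'}=\rho_K$. The two maps $K\mapsto K'$ are inverse to each other. They are continuous, bounded on bounded sets, and sequentially weakly continuous. They commute with translations and preserve localized kernels.
\end{lemma}

\begin{proof}
For $K=0$, \eqref{calculus} is Cauchy's formula. Hence $\psi(T)=(\psi\circ\varphi)(p)-iK_++D$, where $D$ is given by the last two terms of \eqref{calculus} with $R$ replaced by
$$R-R_0=-iRK_+R_0 .$$
Since $\langle\lambda\rangle h$ is integrable, $D$ is Volterra and $pD,Dp\in\HS$, continuously in $K$. So the kernel of $D$ lies in $H^1(\R^2)$ and vanishes for $y<x$. Its trace on the diagonal is therefore zero, and $K'=K+i(D-D^*)$ has the required properties.

By the resolvent identity and Cauchy's theorem, the calculus \eqref{calculus} is multiplicative. Thus $(z-\psi(T))^{-1}=(z-\psi)^{-1}(T)$ for $z\in(\psi\circ\varphi)(\R-2i\delta)$, where the right side is computed with $\eta=\delta$. We insert this in \eqref{calculus} for the other pair. After subtracting one simple pole, the inner integrand has $L^1$ norm $O(\langle z\rangle)$, so Fubini's theorem applies and gives $\psi^{-1}(\psi(T))=T$.

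By \eqref{neumann}, the restriction of $D$ to a square $I\times I$ depends only on $K|_{I\times I}$, continuously in $L^2$. Rellich's theorem then gives weak continuity. Finally, $R_0$ is uniformly bounded on $L^2(e^{\pm2\epsilon x}dx)$ for small $\epsilon$, and $R-R_0=R_0(-iK_+-K_+RK_+)R_0$. So $D$ is localized if $K$ is.
\end{proof}

\subsection{Proof of Theorem \ref{thm:miura}}
Apply Lemma \ref{lem:calculus} to $K=\kappa Q(t)$, and put
$$\cP(t)=\ell^{-1}(L(t))=p+B(t),\qquad B(t)=-i\Gamma(t)_+ .$$
Then $V=2\rho_\Gamma$ and $\Gamma=i(\cP-\cP^*)$. By Proposition \ref{prop:lax},
\begin{equation}\label{laxflow}
\cP(t)=U(t)\cP(0)U(t)^*,\qquad\Gamma(t)=U(t)\Gamma(0)U(t)^* .
\end{equation}
So $\Gamma$ solves the stated equation, and $m=\|\Gamma(t)\|_{\HS}$ is constant. Since $\|B(t)\|_{\HS}\le m$,
\begin{equation}\label{H1}
\|pU(t)u\|\le\|pu\|+2m\|u\|\qquad\text{for all }t .
\end{equation}
Thus $\Gamma(t)$ is bounded in $\cH$, and so is $Q(t)$ by Lemma \ref{lem:calculus}. The solution is therefore global. \qed

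\medskip
From now on $\cP$ and $\Gamma$ denote the operators at time zero, and $u(t)=U(t)u$. The non-real spectrum of $\cP$ consists of isolated eigenvalues of finite multiplicity. By \eqref{volterra}, it lies in $\C_+$. The operators $L(0)$ and $\cP$ are functions of each other, so these eigenvalues are the $k_j$, with the same multiplicities.

Sections \ref{sec:velocity}--\ref{sec:trace} use only the following structure, which we call a \emph{Lax flow}. The operators $U(t)$ are unitary, $U(0)=1$, $\Gamma\in\cH$, and \eqref{laxflow} holds with $\cP(t)=p-i\Gamma(t)_+$. For $u\in H^1$, $u(t)\in C_tL^2$ solves $i\partial_tu=(p^2+V)u$ with $V=2\rho_{\Gamma(t)}$. In particular, \eqref{H1} holds, and
\begin{equation}\label{cont}
\partial_t\int_x^\infty|u(t,y)|^2dy=2\re(\bar u\,pu)(t,x).
\end{equation}

\section{Asymptotic velocity}\label{sec:velocity}

\begin{proposition}\label{prop:A}
There is a self-adjoint operator $A$ with domain $H^1$ and spectral projections $E(\cdot)$ such that the following hold.
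\begin{enumerate}
\item[$(i)$] $X_t:=U(t)^*\frac x{2t}U(t)\to A$ in the strong resolvent sense as $t\to\infty$.
\item[$(ii)$] $N:=\cP-A\in\HS$, and $\frac1T\int_0^T(U^*pU-A)\,dt\to0$ weakly in $\HS$.
\item[$(iii)$] The ranges of $E((-\infty,a))$ and $E((-\infty,a])$ are invariant under $N$.
\item[$(iv)$] Let $\Pi_a$ be the projection onto $\cE_a=\ker(A-a)$, and let $C_a=\Pi_aN|_{\cE_a}$. The nonzero spectrum of $C_a$ consists of the $ib_j$ with $a_j=a$, with multiplicities. For non-real $k\notin\sigma(\cP)$,
\begin{equation}\label{compress}
\Pi_a(\cP-k)^{-1}|_{\cE_a}=(a+C_a-k)^{-1}.
\end{equation}
\end{enumerate}
\end{proposition}

We let $\Lambda$ be the set of eigenvalues of $A$.

\subsection{Schur approximants}
By the Weyl--von Neumann theorem \cite[Section X.2]{Ka}, there is a self-adjoint operator $p_0$ with an orthonormal eigenbasis such that $p-p_0\in\HS$. Let $F_n$ project onto the first $n$ basis vectors, and set
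$$\cP_n=p_0+F_n(\cP-p_0)F_n,\qquad\epsilon_n=\|\cP_n-\cP\|_{\HS}\to0 .$$
The operator $\cP_n$ is the direct sum of a matrix and a self-adjoint diagonal operator. Put the matrix in Schur form, with the real parts of its eigenvalues in increasing order. Then $\cP_n=A_n+N_n$, where $A_n$ is real diagonal and $N_n$ is an upper triangular matrix with imaginary diagonal. Moreover $\|N_n\|_{\HS}\le2\|\im\cP_n\|_{\HS}\le m$.

Let $E_n(a)=\one(A_n\le a)$. Its range is invariant under $\cP_n$. Expand $e^{s\cP_n}$ in a Dyson series in the off-diagonal part. By \eqref{volterra}, on this range its norm is at most $e^{as}\sum_j(ms)^j(j!)^{-3/2}$. The adjoint is treated in the same way. Hence, for $s\ge0$ and $\eta>0$,
\begin{equation}\label{dichotomy}
\|e^{s(\cP_n-a)}E_n(a)\|+\|e^{-s(\cP_n^*-a)}(1-E_n(a))\|\ls_{m,\eta}e^{\eta s}.
\end{equation}
Since $A_n-p$ is uniformly bounded, the projections $E_n(a)$ are uniformly bounded on $H^1$.

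\subsection{A propagation estimate}
\begin{lemma}\label{lem:prop}
Let $u\in H^1$ and $v_-<2a<v_+$. Then, uniformly in $n$,
$$\limsup_{T\to\infty}\Big(\|\one_{x>v_+T}U(T)E_n(a)u\|^2+\|\one_{x<v_-T}U(T)(1-E_n(a))u\|^2\Big)\ls\epsilon_n\|u\|_{H^1}^2 .$$
\end{lemma}

\begin{proof}
Fix $2a<2c<v<v_+$, and put $\sigma=v-2c$ and $\theta=v_+-v$. For $s\ge0$, let $w_s=e^{s(\cP_n-c)}E_n(a)u$. By \eqref{dichotomy}, $\|w_s\|+\|\partial_sw_s\|\ls e^{-\eta s}\|u\|_{H^1}$ for some $\eta>0$. With $r_s=(\cP_n-\cP)w_s$, \eqref{laxflow} gives
\begin{equation}\label{ws}
p\,w_s(t)=\partial_sw_s(t)+cw_s(t)-r_s(t)-B(t)w_s(t).
\end{equation}
Define
$$\mu(t,x)=\int_0^\infty|w_s(t,x)|^2ds,\qquad M(t,x)=\int_x^\infty\mu(t,y)\,dy,\qquad f(t,x)=\int_0^\infty|r_s(t,x)|^2ds,$$
and $q(t,x)=\|B(t,x,\cdot)\|_{L^2}$. For all $t$, we have $\int q^2dx\le m^2$ and $\int f\,dx\ls\epsilon_n^2\|u\|_{H^1}^2$.

We insert \eqref{ws} in \eqref{cont} and integrate in $s$. The term $\partial_sw_s$ contributes $-|w_0(t,x)|^2\le0$. Since $B(t)$ is Volterra, $\int|Bw_s|^2ds\le q^2M$. Therefore
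\begin{equation}\label{gronwall}
(\partial_t+v\partial_x)M\le-\sigma\mu+2\sqrt\mu\,\big(\sqrt f+q\sqrt M\big)\le\frac2\sigma\,(f+q^2M).
\end{equation}
Consider the lines $x=x_0+vt$, $0\le t\le T$, with $x_0\in[\theta T/2,\theta T]$. Averaged over $x_0$, the integrals of $q^2$ and $f$ along these lines are $O(1)$ and $O(\epsilon_n^2\|u\|_{H^1}^2)$, uniformly in $T$. By Chebyshev's inequality, both bounds hold on a set of lines of positive measure. We apply Gronwall's inequality on one of them. Since $M$ is nonincreasing in $x$, this yields
$$M(T,v_+T)\ls M(0,\theta T/2)+\epsilon_n^2\|u\|_{H^1}^2 .$$
The first term on the right tends to $0$ as $T\to\infty$. Finally,
$$\|\one_{x>v_+T}w_0(T)\|^2=-\int_0^\infty\partial_s\|\one_{x>v_+T}w_s(T)\|^2ds\ls M(T,v_+T)^{1/2}\|u\|_{H^1}.$$
This proves the first bound. The second is its mirror image. One takes $c<a$ and $w_s=e^{-s(\cP_n^*-c)}(1-E_n(a))u$, integrates $\mu$ over $(-\infty,x)$, and uses that the kernel of $B^*$ is supported in $y<x$.
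\end{proof}

\subsection{Proof of Proposition \ref{prop:A}}
\textbf{(Step 1. Existence of $A$)} Let $\chi\in C_c(\R)$ have modulus of continuity $\omega$, and let $u\in H^1$. Cover a neighborhood of the support of $\chi$ by consecutive intervals of length $\eta$. Split $u$ by the spectral projections of $A_n$ on these intervals and on the two remaining half-lines. By Lemma \ref{lem:prop}, for large $t$ each piece lies, up to $O(\epsilon_n^{1/2})$, in the spectral subspace of $X_t$ for the $\eta$-neighborhood of its interval. These neighborhoods have bounded overlap. Hence
$$\limsup_{t\to\infty}\|(\chi(X_t)-\chi(A_n))u\|\ls\omega(2\eta)\|u\|+O_{\eta,u}(\epsilon_n^{1/2}).$$
So $\chi(X_t)$ and $\chi(A_n)$ converge strongly to the same limit. This limit is a $*$-homomorphism in $\chi$. It is nondegenerate, because $\sup_n\|A_nu\|<\infty$ for $u\in H^1$. It therefore defines a self-adjoint operator $A$, and both $X_t$ and $A_n$ converge to $A$ in the strong resolvent sense. The projections on half-lines converge strongly when the endpoint is not in $\Lambda$.

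\textbf{(Step 2. Proof of $(ii)$ and $(iii)$)} For $u\in C_c^\infty$, \eqref{cont} and \eqref{laxflow} give
$$X_tu=\frac x{2t}u+\cP u-\bar B(t)u,\qquad\bar B(t)=\frac1t\int_0^tU^*BU\,ds .$$
Let $N$ be a weak limit point of $\bar B(t)$ in $\HS$. Passing to the limit in $u=(X_t-i)^{-1}(X_t-i)u$, we find that $u\in D(A)$ and $Au=(\cP-N)u$. As $\cP-N$ is a bounded symmetric perturbation of $p$, it equals $A$. In particular, $N$ is unique, and $(ii)$ follows.

Triangularity of $B(t)$ gives $\one(X_t>a)\,U^*BU\,\one(X_t\le a)=0$. This implies $(iii)$ for $a\notin\Lambda$, and monotone limits give it for all $a$.

\textbf{(Step 3. Proof of $(iv)$)} For an interval $J$, let $\cP_J$ be the compression of $\cP$ to the range of $E(J)$. Taking the Laplace transform in \eqref{dichotomy}, we get, for $\re k<a$ and $u\in H^1$,
$$\|(1-E_n(a))u\|\ls\|(1-E_n(a))(\cP_n-k)u\| .$$
The constant depends only on $m$ and on a lower bound for $a-\re k$. We let $n\to\infty$ for $a\notin\Lambda$, and then take monotone limits in $a$. It follows that $\cP_J-k$ is bounded below for $\re k<a$, when $J=(a,\infty)$ or $J=[a,\infty)$. It is invertible for very negative $\re k$, hence for all $\re k<a$. The same argument for $\cP^*$ treats left half-lines. Since $\cE_a$ is invariant under $\cP_{[a,\infty)}$ and $\cP_{(-\infty,a]}^*$, and $C_a$ is compact, we get $\sigma(C_a)\subset i\R$.

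Now let $k=a+ib$ with $b\ne0$. Since $N$ is compact, $\|\cP_{(a,a+\eta]}-a\|\to0$ as $\eta\to0$. So $\cP_{(a,\infty)}-k$ is block triangular with invertible diagonal blocks, and it is invertible. The same holds for $\cP_{(-\infty,a)}-k$. Thus $\cP$ is block triangular with respect to $(-\infty,a)$, $\{a\}$, $(a,\infty)$, and the outer blocks have no spectrum near $k$. The Riesz projections of $\cP$ and $a+C_a$ at $k$ therefore have the same trace. Finally, \eqref{compress} holds for $|\im k|>m$ by block inversion, and in general by analytic continuation. \qed

\section{Soliton resolution: Proof of the main theorem}\label{sec:resolution}

\subsection{Decoupling of the velocities}
For $a\in\Lambda$, put
$$\Gamma_a=\Pi_a\Gamma\Pi_a=i(C_a-C_a^*),\qquad V_a(t)=2\rho_{U(t)\Gamma_aU(t)^*}.$$
For $a\notin\Lambda$, we set $\Gamma_a=0$ and $V_a=0$.

\begin{lemma}\label{lem:decouple}
Let $t_n\to\infty$.
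\begin{enumerate}
\item[$(i)$] If $x_n/t_n\to2a$ and $u\perp\cE_a$, then $u(t_n,\cdot+x_n)\to0$ in $L^2_{\rm loc}$. The translates of $U(t_n)(\Gamma-\Gamma_a)U(t_n)^*$ by $x_n$ tend to $0$ weakly in $\cH$. If $|x_n|/t_n\to\infty$, the same holds for all $u$ and for $\Gamma(t_n)$.
\item[$(ii)$] The series $\sum_aV_a(t)$ converges in $L^2$, uniformly in $t$. As $t\to\infty$, $\|V-\sum_aV_a\|_{L^2}\to0$, and $\langle V_a,V_{a'}\rangle\to0$ for $a\neq a'$.
\item[$(iii)$] For every $\epsilon>0$, $V(t)$ is within $\epsilon$ in $L^2$ of a function bounded in $L^1\cap L^\infty$ uniformly in $t$. The same holds for $V_a(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The claims on $u$ in $(i)$ follow from Proposition \ref{prop:A}$(i)$. The claims on operators follow by finite-rank approximation and \eqref{H1}.

By \eqref{density} and \eqref{H1}, $\|\rho_{UKU^*}\|_{H^{1/2}}\ls\|K\|_{H^1}$ uniformly in $t$. Approximating $\Gamma$ and $\Gamma_a$ by finite-rank operators gives $(iii)$.

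The $H^1$ norm is equivalent to $(\|\langle A\rangle K\|_{\HS}^2+\|K\langle A\rangle\|_{\HS}^2)^{1/2}$, for which the blocks $\Gamma_a$ are orthogonal. So $\sum_a\Gamma_a$ converges in $\cH$. The difference $\Gamma-\sum_a\Gamma_a$ lies in the closed span of the operators $|u\rangle\langle u'|$, where $u,u'\in H^1$ and, for every $a$, one of them is orthogonal to $\cE_a$. By $(i)$ and \eqref{H1}, such products $u(t)\overline{u'(t)}$ tend to $0$ in $L^\infty$. They are bounded in $L^1$, so they tend to $0$ in $L^2$. This proves $(ii)$, the last claim again by finite-rank approximation.
\end{proof}

\subsection{The asymptotic Riccati equation}
Fix $a\in\Lambda$ and write $C=C_a$. Define
$$Z(t)=e^{-iax}U(t)|_{\cE_a},\qquad K(t)=Z\Gamma_aZ^*,\qquad G(t,x)=Z^*\one_{>x}Z .$$
Then $2\rho_K=V_a$. The operator $pZ=e^{-iax}(UN-BU)|_{\cE_a}$ has Hilbert--Schmidt norm at most $2m$. So evaluation at $x$ defines uniformly bounded linear forms $Z(t,x)$ on $\cE_a$, and $\partial_xG=-Z(t,x)^*Z(t,x)$.

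\begin{lemma}\label{lem:ode}
The uniformly bounded operators $\cR(t)=(p-iK_+)Z-ZC$ tend to $0$ strongly as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $w\in\cE_a$ and $E_-=E((-\infty,a))$. By Proposition \ref{prop:A}$(iii)$, $E_-N^*w=0$. Since $N-N^*=-i\Gamma$, this gives $\cP w=(a+C)w-iE_-\Gamma w$. Therefore
$$-ie^{iax}\cR(t)w=(U\Gamma U^*)_+w(t)-(U\Pi_a\Gamma\Pi_aU^*)_+w(t)-UE_-\Gamma w .$$
With $U$ and $A$ fixed, the right side is linear and uniformly bounded in $\Gamma\in\HS$. It suffices to treat $\Gamma=|u\rangle\langle u'|$, where each of $u,u'$ has $A$-spectrum in $(-\infty,a-\eta]$, in $\{a\}$, or in $[a+\eta,\infty)$. The first term is then
$$u(t,x)\int_x^\infty\overline{u'(t,y)}\,w(t,y)\,dy ,$$
and we apply Proposition \ref{prop:A}$(i)$.

If $u'\perp\cE_a$, the integral tends to $0$ uniformly, and the other two terms vanish. Let $u'\in\cE_a$. If $u\in\cE_a$, the first two terms cancel and the third vanishes. If $u$ has spectrum above $a$, the first term tends to $0$ and the others vanish. If $u$ has spectrum below $a$, the first term is $\langle u',w\rangle u(t)+o(1)$, which cancels the third, and the second vanishes.
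\end{proof}

\begin{lemma}\label{lem:limit}
Let $t_n\to\infty$ and $x_n\in\R$. Along a subsequence, $Z(t_n,x+x_n)\to Y(x)$ and $G(t_n,x+x_n)\to G(x)$ weakly, for all $x$. The limits satisfy
\begin{equation}\label{riccati}
Y'=iY\big(C(1-G)+C^*G\big),\qquad G'=-Y^*Y=i\big(GC(1-G)-(1-G)C^*G\big).
\end{equation}
Moreover, $V_a(t_n,\cdot+x_n)$ converges weakly to the $C$-soliton with data $G(0)$, $y=Y(0)$.
\end{lemma}

\begin{proof}
Since $(K_+Z)(x)=Z(x)\Gamma_aG(x)$, Lemma \ref{lem:ode} reads $Z'=iZ(C+i\Gamma_aG)+i\cR$. We use this to differentiate $Z(x)^*Z(x)$, and integrate from $x$ to $\infty$. This gives
$$Z(x)^*Z(x)=-iGC+iC^*G+G\Gamma_aG+o(1),$$
in the weak operator topology and uniformly in $x$. By Arzel\`a--Ascoli, the limits exist along a subsequence. Since $\Gamma_a$ is compact, we can pass to the limit in both identities and in the kernel $Z(x)\Gamma_aZ(x')^*$. As $\Gamma_a=i(C-C^*)$, we obtain \eqref{riccati}, which contains \eqref{rankone} at $x=0$.

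Let $S$ solve $S'=-i(C(1-G)+C^*G)S$ with $S(0)=1$. By \eqref{riccati},
$$(YS)'=0,\qquad(GS)'=-iC^*GS,\qquad((1-G)S)'=-iC(1-G)S .$$
Hence $S(x)=e^{-ixC}(1-G(0))+e^{-ixC^*}G(0)$ and $Y=Y(0)S^{-1}$.
\end{proof}

In the matrix case, the equation for $S$ gives $\partial_x^2\log\det S=\Tr(\Gamma_aG')=-Y\Gamma_aY^*$, which is the determinant formula of the introduction.

\subsection{Proof of Theorem \ref{thm:main}}
Part $(i)$ is Proposition \ref{prop:A}$(iv)$. The sequence $V(t_n)$ is bounded in $H^{1/2}(\R)$. We use the standard profile decomposition for the embedding $H^{1/2}\subset L^4$ (see \cite{Ge,TF}). Along a subsequence,
$$V(t_n)=\sum_{i\le I}W^i(\cdot-x_n^i)+r_n^I,\qquad\lim_{I\to\infty}\limsup_{n\to\infty}\|r_n^I\|_{L^4}=0,$$
where $W^i\ne0$ is the weak limit of $V(t_n,\cdot+x_n^i)$ and $|x_n^i-x_n^{i'}|\to\infty$ for $i\neq i'$.

By Lemma \ref{lem:decouple}$(i)$ and a diagonal extraction, $x_n^i/t_n\to2a^i$ with $a^i\in\Lambda$, and $W^i$ is the weak limit of $V_{a^i}(t_n,\cdot+x_n^i)$. By Lemma \ref{lem:limit}, it is a $C_{a^i}$-soliton. The same lemmas identify the weak limit of the translates of $\Gamma(t_n)$, so $(iii)$ follows from Lemma \ref{lem:calculus}.

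Finally, $r_n^I(\cdot+x_n^i)\rightharpoonup0$ for $i\le I$. By Lemma \ref{lem:decouple}$(iii)$,
$$\|r_n^I\|_{L^2}^2=\langle r_n^I,V(t_n)\rangle+o(1)\le\epsilon\|r_n^I\|_{L^2}+O_\epsilon(\|r_n^I\|_{L^4})+o(1).$$
This gives the convergence in $L^2$. \qed

\section{The mean trace formula}\label{sec:trace}

Theorem \ref{thm:trace} follows from Lemma \ref{lem:decouple}$(ii)$ and the next proposition.

\begin{proposition}\label{prop:trace}
For each $a\in\Lambda$, $\displaystyle\lim_{T\to\infty}\frac1T\int_0^T\|V_a(t)\|_{L^2}^2dt=\frac{16}3\sum_{a_j=a}b_j^3$.
\end{proposition}

\begin{proof}
In this proof, put $B=-iK_+$ and $P=p+B$, so that $P^*=P+iK$. By Lemma \ref{lem:ode},
$$PZ=ZC+\cR,\qquad P^*Z=ZC^*+\cR,\qquad\|\cR\Gamma_a\|_{\HS}\to0 .$$
The operators $pZ$, $PZ$ and $P^*Z$ are bounded in $\HS$. Since $C-C^*=-i\Gamma_a$, telescoping $C^3-C^{*3}$ gives
\begin{align*}
-2\im\Tr C^3&=\Tr(C\Gamma_aC+C^*\Gamma_aC+C^*\Gamma_aC^*)\\
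&=\Tr(PKP+P^*KP+P^*KP^*)+o(1).
\end{align*}
We expand in $B$. The quadratic terms add up to $-2\im\Tr B^3$, which is zero because $B$ is Volterra. Let $\alpha=\Tr(pKB)$. Since $B^*=B+iK$ and $\Tr(pK^2)$ is real, each of the six linear terms has real part $\re\alpha$. Thus
$$-2\im\Tr C^3=3\Tr(pKp)+6\re\alpha+o(1).$$
In the same way,
$$\re\Tr(Z^*pZ\,\Gamma_aC)=\re\Tr(pKP)+o(1)=\Tr(pKp)+\re\alpha+o(1).$$
On the other hand,
$$\re\alpha=-\frac12\iint_{x>y}\partial_x|K(x,y)|^2\,dx\,dy=\frac12\int\rho_K^2=\frac18\|V_a\|_{L^2}^2 .$$
Eliminating $\Tr(pKp)$, we arrive at
$$\|V_a(t)\|_{L^2}^2=-\frac{16}3\im\Tr C^3-8\re\Tr(Z^*pZ\,\Gamma_aC)+o(1).$$
By Proposition \ref{prop:A}$(ii)$, the time average of $Z^*pZ=\Pi_a(U^*pU-A)\Pi_a$ tends to $0$ weakly in $\HS$. By Lidskii's theorem, $\Tr C^3=-i\sum_{a_j=a}b_j^3$.
\end{proof}

We will need the following consequence.

\begin{lemma}\label{lem:rage}
Suppose that no eigenvalue has real part $a$. Then there is a set $\mathcal T\subset\R_+$ of density one with the following property. If $\mathcal T\ni t_n\to\infty$ and $x_n/t_n\to2a$, then $u(t_n,\cdot+x_n)\to0$ in $L^2_{\rm loc}$ for every $u\in L^2$.
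\end{lemma}

\begin{proof}
By Lemma \ref{lem:decouple}$(i)$, we may assume that $a\in\Lambda$ and $u\in\cE_a$. By Proposition \ref{prop:trace}, $\int e^{-|s|}\|V_a(t+s)\|_{L^2}^2ds\to0$ along a set $\mathcal T$ of density one. Then $V(t_n+s,x_n+x)\rightharpoonup0$ in $L^2_{\rm loc}(\R^2)$. So every limit point of $u(t_n+s,x_n+x)$ solves the free Schr\"odinger equation. The corresponding limit of the translates of $\Gamma(t_n+s)$ is a free evolution with zero density, and it vanishes by \eqref{density}.

In the notation of Lemma \ref{lem:limit}, this means that $Y(x)\Gamma_aY(x')^*=0$. Hence $Y(x)\Gamma_a(G(x)-G(0))=0$, and \eqref{riccati} becomes
$$pY=YC_0,\qquad C_0=C+i\Gamma_aG(0).$$
Here $Y:\cE_a\to L^2$ is bounded and $C_0$ is compact. An operator intertwining two bounded operators with disjoint spectra is zero. So $\one_J(p)Y=0$ for every compact interval $J$ disjoint from the countable set $\sigma(C_0)$. Thus $Y=0$.
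\end{proof}

\section{Resolution into dark solitons}\label{sec:classical}

\subsection{Localized data}
We prove Theorem \ref{thm:classical}$(ii)$. By Lemma \ref{lem:calculus}, $B(0)=\omega B_1\omega$, where $\omega=e^{-\epsilon|x|}$ and $B_1$ is Volterra. With $R_0=(p-k)^{-1}$ and $T(k)=\omega R_0\omega$,
\begin{equation}\label{BS}
(\cP-k)^{-1}=R_0-R_0\,\omega B_1(1+T(k)B_1)^{-1}\omega R_0 .
\end{equation}
For $k\in\C_\pm$, the kernel of $T(k)$ is $\pm i\omega(x)e^{ik(x-y)}\omega(y)\one_{\pm(x-y)>0}$. It extends to a holomorphic $\HS$-valued function $T_\pm$ on $\pm\im k>-\epsilon$.

Since $T_-$ is Volterra, $1+T_-B_1$ is always invertible. As $|k|\to\infty$ in $\overline{\C_+}$, $T_+\to0$ weakly, so $\|(T_+B_1)^2\|\to0$. By the analytic Fredholm theorem, $(1+T_+B_1)^{-1}$ has finitely many poles in $\overline{\C_+}$. In particular, there are finitely many eigenvalues.

Fix $a\in\Lambda$. By \eqref{BS} and \eqref{compress}, $\|(C_a-z)^{-1}\|\ls|\im z|^{-n}$ near $z=0$, for some $n$. The logarithm of this norm is subharmonic for small $z\ne0$. Averaging over discs of radius $|z|/2$ improves the bound to $|z|^{-n}$. So $0$ is at worst a pole of the resolvent of $C_a$.

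Suppose that $C_aw=0$. By \eqref{compress}, $b\,|\langle w,(\cP-a+ib)^{-1}w\rangle|=\|w\|^2$ for $b>0$. The left side tends to $0$ as $b\to0$, by \eqref{BS}. Indeed, $b\langle w,R_0w\rangle\to0$, since $p$ has no eigenvalue. Also $\|\omega(p-a\pm ib)^{-1}w\|=o(b^{-1/2})$, since this quantity is $O(b^{-1/2}\|w\|_{L^2})$ in general and $O(1)$ for $w\in L^1$. Thus $w=0$.

A pole of the resolvent is an eigenvalue, so $C_a$ is invertible. Being compact, it is a matrix, and $\Lambda=\{a_j\}$.

If $Q_0$ is generic, then $\dim\cE_a=1$, $C_a=ib$ and $V_a=-4b|Z|^2$. Choose $x(t)$ with $G(t,x(t))=\frac12$; by Proposition \ref{prop:A}$(i)$, $x(t)/t\to2a$. By Lemma \ref{lem:limit}, every limit point of $|Z(t,\cdot+x(t))|^2$ equals $\frac b2\sech^2bx$. This function has integral one, so the convergence holds in $L^1$, and then in $L^2$. Lemma \ref{lem:decouple}$(ii)$ completes the proof. \qed

\subsection{Removing one eigenvalue}
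Let $\cP e=ke$ with $\|e\|=1$ and $k=a+ib\in\C_+$. At each time,
\begin{equation}\label{eigen}
e'=ike-\Gamma_+e .
\end{equation}
By \eqref{volterra}, a solution that vanishes on a right half-line vanishes identically. So we can define
$$\nu=\int_x^\infty|e|^2>0,\qquad\phi=\frac e\nu,\qquad\beta=\frac{|e|^2}\nu,\qquad\cD u=u-\phi\int_x^\infty\bar eu .$$
Integrating \eqref{eigen} gives $|e|^2=2b\nu+\langle\one_{>x}e,\Gamma\one_{>x}e\rangle$. Hence $\beta\le2b+m$.

\begin{lemma}\label{lem:darboux}
The operators $\wt U(t)=\cD(t)U(t)\cD(0)^*$ and $\wt\Gamma=\cD\Gamma\cD^*$ form a Lax flow with potential $\wt V=V+2\beta'$. Its eigenvalues are the $k_j$, with one copy of $k$ removed. Moreover, for some $h\in L^2$,
\begin{equation}\label{phi}
(p-\bar k)\phi(t,x)+i\int_{-\infty}^x\wt\Gamma(t,x,y)\phi(t,y)\,dy=(\wt U(t)h)(x).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{(Step 1. Mapping properties)} Differentiation in $x$ shows that
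$$\int_x^\infty|\cD u|^2=\int_x^\infty|u|^2-\frac1\nu\Big|\int_x^\infty\bar eu\Big|^2 .$$
So $\cD^*\cD=1-|e\rangle\langle e|$. The adjoint $\cD^*u=u-e\int_{-\infty}^x\bar\phi u$ is injective, so $\cD\cD^*=1$. Hence $\wt U$ is unitary.

The commutator $[\cD,p]$ has kernel $-i(\phi'(x)\bar e(y)+\phi(x)\bar e'(y))\one_{y>x}$. By \eqref{eigen}, it is the sum of $-i(\beta-2b)(1-\cD)$ and two terms containing $\Gamma_+e$. These two terms are Hilbert--Schmidt, because $|\Gamma_+e|\le q\sqrt\nu$ with $\|q\|_{L^2}\le m$, and $\int_{-\infty}^x|\phi|^2=\nu^{-1}-1$. Thus $\cD$ and $\cD^*$ are bounded on $H^1$ uniformly in $t$, and $\wt\Gamma\in\cH$.

\textbf{(Step 2. The new Lax operator)} The operator $\wt\cP=\cD\cP\cD^*$ is unitarily equivalent to the quotient of $\cP$ by $\C e$, which gives the claim on eigenvalues. It satisfies $\wt\cP\cD=\cD\cP$, and $\wt B=\wt\cP-p$ is bounded. If $u$ vanishes on $(x,\infty)$, then $\cD^*u$ is a multiple of $e$ there, so $\wt\cP u$ vanishes there. Hence $\wt B$ is triangular.

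Since $\wt B-\wt B^*=-i\wt\Gamma$, the operator $\wt B+i\wt\Gamma_+$ is triangular and self-adjoint. It is therefore a multiplication operator. The identity
\begin{equation}\label{Btilde}
\wt B=B+[\cD,p]+\wt B(1-\cD)-(1-\cD)B
\end{equation}
shows that its compression to any bounded interval is compact, so it vanishes. Thus $\wt\cP=p-i\wt\Gamma_+$. The kernels of the last two terms in \eqref{Btilde} are integrals over $(x,y)$, and they tend to $0$ in $L^2_{\rm loc}$ as $y-x\downarrow0$. Therefore $\rho_{\wt\Gamma}=\rho_\Gamma+\beta'$.

\textbf{(Step 3. The evolution)} For $u\in H^1$, put $I=\int_x^\infty\overline{e(t)}u(t)$. Then $I'=-\bar eu$ and $i\partial_tI=\bar eu'-\bar e'u$, and the same formulas with $u=e$ hold for $\nu$. With $\mathcal L=i\partial_t+\partial_x^2-V-2\beta'$, they give
$$\mathcal L\phi=0,\qquad\mathcal L(\phi I)=-2\beta'u=\mathcal Lu .$$
So $\mathcal L(\cD u)=0$. Since $\cD(t)U(t)=\wt U(t)\cD(0)$, \eqref{laxflow} is inherited by the new flow.

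\textbf{(Step 4. Proof of \eqref{phi})} For $u\in C_c^\infty$, we have $\cP\cD^*u=\cD^*\wt\cP u+\langle e,\cP\cD^*u\rangle e$. To the right of the support of $u$, each term is a multiple of $e$. Comparing coefficients gives
$$\langle\phi,(\wt\cP-k)u\rangle=\langle\cD\cP^*e,u\rangle .$$
This is \eqref{phi} with $h=\cD(0)\cP^*e$.
\end{proof}

\subsection{Generic data}
We prove Theorem \ref{thm:classical}$(i)$. Let $k=a+ib$ be an eigenvalue of a generic solution. The flow $\wt U$ has no eigenvalue with real part $a$. Let $\mathcal T$ be the set given by Lemma \ref{lem:rage} for $\wt U$.

\textbf{(Step 1. Identification of the profiles)} Let $\mathcal T\ni t_n\to\infty$ and $x_n/t_n\to2a$. Put $\phi_n=\nu(t_n,x_n)^{1/2}\phi(t_n,\cdot+x_n)$. Then
$$\int_{-\infty}^0|\phi_n|^2\le1,\qquad\beta(t_n,x+x_n)=\frac{|\phi_n(x)|^2}{1+\int_0^x|\phi_n|^2}.$$
Since $\beta$ is bounded, $\phi_n(0)$ is bounded, and $\phi_n$ is bounded in $L^2(-\infty,R)$ for every $R$. By Lemma \ref{lem:rage}, $\|\one_{|x-x_n|<R}\wt U(t_n)h\|\to0$ and $\|\one_{|x-x_n|<R}\wt\Gamma(t_n)\|_{\HS}\to0$. By \eqref{phi}, a subsequence of $\phi_n$ converges locally uniformly to $ce^{i\bar kx}$, with $|c|^2\le2b$. Consequently, $\beta(t_n,\cdot+x_n)$ converges locally uniformly to
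\begin{equation}\label{tanh}
0,\qquad2b,\qquad\text{or}\qquad b\big(1+\tanh b(x-x_0)\big).
\end{equation}
Since $V=\wt V-2\beta'$, every nonzero weak limit of $V_a(t_n,\cdot+x_n)$ is a translate of $W_b$.

\textbf{(Step 2. There is exactly one soliton)} Suppose that there were two such limits, at points $x_n^1<x_n^2$ drifting apart. Then $\beta$ would be near $2b$ just to the right of $x_n^1$, and near $0$ just to the left of $x_n^2$. Let $y_n$ be the last point between these regions where $\beta=b$. Then $\beta<b$ on $(y_n,y_n+1)$, which contradicts \eqref{tanh} at $y_n$.

The profile decomposition of Section \ref{sec:resolution} applies to $V_a$. It now shows that, along $\mathcal T$, $V_a(t)$ approaches in $L^2$ the set consisting of $0$ and the translates of $W_b$. By Proposition \ref{prop:trace}, the mean of $\|V_a\|_{L^2}^2$ is $\frac{16}3b^3=\|W_b\|_{L^2}^2$. So $V_a(t)$ is close to $0$ only on a set of density zero. We choose $x(t)$ piecewise constant and nearly optimal when $t\in\mathcal T$ and $V_a(t)$ is close to a soliton, and $x(t)=2at$ otherwise. By Lemma \ref{lem:decouple}$(i)$, $x(t)/t\to2a$, and
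$$\frac1T\int_0^T\|V_a(t)-W_b(\cdot-x(t))\|_{L^2}^2dt\to0 .$$
We apply this to $k_1,\dots,k_J$. For the other velocities, we use Lemma \ref{lem:decouple}$(ii)$ and Proposition \ref{prop:trace}. This gives the stated limit.

\textbf{(Step 3. Genericity)} By Theorem \ref{thm:miura}, we may work with $\Gamma$. For compact $\Omega\subset\C_+$, consider the set of $\Gamma\in\cH$ whose eigenvalues in $\Omega$ are simple with distinct real parts. It is open. By Baire's theorem, it suffices to show that it is dense.

Each eigenvalue has geometric multiplicity one. Indeed, if an eigenfunction vanishes at $x_0$, then \eqref{eigen} gives $\|\one_{>x_0}e\|\le b^{-1}\|\one_{>x_0}\Gamma\|\,\|\one_{>x_0}e\|$, which is impossible for large $x_0$. Let $\Pi$ be the Riesz projection of $\cP$ for $\Omega$, of rank $n$. The minimal polynomial of $\cP$ on its range then has degree $n$. No nonzero element of this range vanishes on a right half-line, since such elements form an invariant subspace without eigenvectors.

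For $B'\in C_c^\infty(\{y>x\})$, $\cP+B'$ is the Lax operator of $\Gamma+i(B'-B'^*)$. For small $B'$, the first $n$ power sums of the $n$ perturbed eigenvalues are holomorphic in $B'$. Their differentials at $0$ are $j\Tr(\cP^{j-1}\Pi B')$, $1\le j\le n$.

If these were linearly dependent, the kernel of $r(\cP)\Pi$ would vanish for $x>y$, for some polynomial $r\ne0$ of degree less than $n$. Then $r(\cP)\Pi\one_{<x_0}=0$ for all $x_0$, so $r(\cP)\Pi=0$, a contradiction. The power sums therefore form a submersion. Every nearby configuration of eigenvalues is attained by a small $B'$, which proves density. \qed

\end{document}
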